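\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\Z{{\mathbb Z}}
\newcommand\R{{\mathbb R}}
\newcommand\C{{\mathbb C}}
\newcommand\mG{{\mathcal G}}
\newcommand\dee{\partial}
\newcommand\diam{\operatorname{diam}}
\newcommand\dist{\operatorname{dist}}
\newcommand\osc{\operatorname{osc}}
\newcommand\md{\operatorname{mod}}
\newcommand\Mod{\operatorname{Mod}}
\newcommand\no{\noindent}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title[Co-Hopfian hyperbolic groups]{Hyperbolic groups with co-Hopfian\\
carpet and Menger curve boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that there are quasi-isometrically co-Hopfian hyperbolic groups whose
boundary at infinity is a Sierpi\'nski carpet, and others whose boundary is a
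Menger curve. The former include the fundamental group of every compact
hyperbolic 3-manifold with non-empty totally geodesic boundary whose limit set
has the combinatorial Loewner property. The latter include all cocompact
lattices of Fuchsian buildings. We also prove that every quasisymmetric
embedding of the double of the standard Sierpi\'nski carpet into itself is an
isometry onto. These results answer questions of Merenkov and of Kapovich and
Lukyanenko.
\end{abstract}

\maketitle

\section{Introduction}\label{S:Intro}

\no
An embedding $f$ of one metric space into another is \emph{quasisymmetric} if,
for some homeomorphism $\eta$ of $[0,\infty)$, the inequality
$d(x,y)\leq t\,d(x,z)$ always implies
$d(f(x),f(y))\leq\eta(t)\,d(f(x),f(z))$. A space is \emph{quasisymmetrically
co-Hopfian} if it admits no such embedding onto a proper subset of itself. On
the large scale, a space or a finitely generated group is
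\emph{quasi-isometrically co-Hopfian} if all its quasi-isometric
self-embeddings have coarsely dense image. For a Gromov hyperbolic group $G$,
the first property for the boundary $\dee_\infty G$ implies the second for
$G$, see~\cite[Section~1]{Me10}.

Spheres are co-Hopfian by invariance of domain. The Sierpi\'nski carpet and the
Menger curve contain many topological copies of themselves, so for them the
question depends on the metric. Merenkov~\cite{Me10} constructed a
quasisymmetrically co-Hopfian carpet, and with it a quasi-isometrically
co-Hopfian hyperbolic space with carpet boundary. Hakobyan~\cite{Ha17}
constructed co-Hopfian Menger curves and Sierpi\'nski spaces of all dimensions.
These examples are made by cutting slits, which single out a direction that
embeddings have to respect, and they do not come from groups. Kapovich and
Lukyanenko~\cite{KL12} proved the quasi-isometric co-Hopfian property for
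non-uniform lattices in rank one Lie groups other than the isometry group of the
hyperbolic plane. They asked for hyperbolic groups with this property and with
carpet or Menger curve boundary~\cite[Problem~1.11]{KL12}. To our knowledge, no
hyperbolic group whose boundary is not a sphere has been shown to have it,
see~\cite[Section~1.3]{Ha17}.

Three natural candidates are left open in~\cite{Me10}: the fundamental groups of
compact hyperbolic 3-manifolds with totally geodesic boundary, the
Bourdon--Pajot buildings, and the double of the standard carpet. We settle the
last two cases. We settle the first for limit sets with the combinatorial
Loewner property of~\cite{BK13}, which is recalled in Section~\ref{S:Mod}.

\begin{theorem}\label{T:Carpet}
Let $G$ be the fundamental group of a compact hyperbolic 3-manifold or
3-orbifold with non-empty totally geodesic boundary. If the Sierpi\'nski carpet
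$\dee_\infty G$ has the combinatorial Loewner property, then it is
quasisymmetrically co-Hopfian, and $G$ is quasi-isometrically co-Hopfian.
\end{theorem}

Bourdon and Kleiner~\cite[Section~1.2]{BK13} verified the hypothesis for an
infinite family of Coxeter groups that contains
$$
\langle s_1,\dots,s_4\mid s_i^2=(s_is_j)^m=1\ \text{for}\ i\neq j\rangle,
\qquad m\geq4.
$$
This is the group generated by the reflections in the hexagonal faces of a
regular truncated tetrahedron with dihedral angle $\pi/m$. Thus these groups
are quasi-isometrically co-Hopfian, and so are the 3-manifold groups of finite
index in them.

\begin{theorem}\label{T:Building}
Let $\Delta$ be a thick Fuchsian building that admits a cocompact lattice $G$,
for instance a Bourdon building $I_{p,q}$ with $p\geq5$ and $q\geq3$. Then the
Menger curve $\dee_\infty\Delta$ is quasisymmetrically co-Hopfian, and $\Delta$
and $G$ are quasi-isometrically co-Hopfian.
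\end{theorem}

In both settings we prove somewhat more. If $G_0$ is any hyperbolic group whose
boundary has the combinatorial Loewner property with the same exponent as
$\dee_\infty G$, then every quasi-isometric embedding of $G_0$ into $G$ is a
quasi-isometry, see Theorem~\ref{T:Groups}.

Let $S\subset[0,1]^2$ be the standard middle-ninth Sierpi\'nski carpet. Let $DS$
consist of two copies of $S$ glued along the outer square, with the path metric.

\begin{theorem}\label{T:Double}
Every quasisymmetric embedding of $DS$ into itself is onto, and is an isometry.
\end{theorem}

We have not been able to remove the Loewner hypothesis from
Theorem~\ref{T:Carpet}, and there are carpet groups that do not satisfy
it~\cite{BK15}. On the other hand, Cannon's conjecture implies that every
hyperbolic group with carpet boundary is, up to a finite kernel, an orbifold
group as in that theorem~\cite{KK00}. A proof of this conjecture has been
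announced in~\cite{OA26}. We do not use it.

The known rigidity theorems for these spaces
\cite{BKM09,BM20,BP00,Me14,Xi06} concern maps that are onto or have open image.
They enter our proofs as follows. At a density point of its image, an embedding
blows up to a surjective map, and so its infinitesimal distortion there has a
universal bound. If the other points are negligible, then \emph{all} iterates of
the embedding satisfy a modulus inequality with the same constant. In
Section~\ref{S:Iter} we deduce that the embedding is onto as soon as it
preserves a non-zero one-dimensional cohomology class. This is modeled on the
classical fact that the iterates of a holomorphic self-map of a hyperbolic
Riemann surface degenerate unless the map is an automorphism. Another blow-up
reduces the general case to that of an embedding close to the identity.

For buildings the other points are negligible by the Lebesgue density theorem.
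For carpets this is the main difficulty. We have no Ahlfors regular Loewner
metric at our disposal, and in general a space with the combinatorial Loewner
property can have a porous subset of full conformal dimension~\cite{AE24}. In
Section~\ref{S:Plane} we use planarity to prove that the energy measures of
extremal functions are doubling, and these measures take the place of the
Hausdorff measure.

\section{Combinatorial modulus}\label{S:Mod}

\no
Fix $Q>1$. All spaces in this section and the next are proper, doubling, and
have more than one point. They are also \emph{linearly connected}, i.e., any
points $x,y$ lie on a curve of diameter at most $Cd(x,y)$. We write $B(x,r)$ for
an open ball and $\osc(u,A)$ for the diameter of $u(A)$. Unless we say
otherwise, $C$ is a constant that depends only on the spaces and on $Q$, and may
change from line to line.

For $\delta>0$ choose a maximal $\delta$-separated subset of $X$. A
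\emph{weight} is a non-negative function $\rho$ on this set. The
$\rho$-\emph{length} of a curve $\gamma$ is the sum of $\rho(z)$ over those $z$
for which $B(z,\delta)$ meets $\gamma$. A weight is \emph{admissible} for a
curve family $\Gamma$ if all curves of $\Gamma$ have $\rho$-length at least one.
We put
$$
\md_\delta(\Gamma)=\inf_{\rho\ \rm admissible}\sum_z\rho(z)^Q,\qquad
\Mod(\Gamma)=\limsup_{\delta\to0}\md_\delta(\Gamma).
$$
Both are monotone and finitely subadditive. Choosing another separated set, or
changing $\delta$ by a bounded factor, changes $\md_\delta$ by a bounded factor.

We call $X$ \emph{combinatorially Loewner}, with exponent $Q$, if it satisfies
the following two conditions.
\begin{itemize}
\item[(L)] For each $D\geq1$ there is $L\geq1$ with the following property. If
$E,F\subset B(x,r)$ are continua of diameter at least $r/D$ and
$\delta\leq r/L$, then the curves that join $E$ and $F$ in $B(x,Lr)$ have
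$\md_\delta\geq1/L$.
\item[(U)] If $\delta\leq r$, then the curves that join $B(x,r)$ and
$X\setminus B(x,2r)$ have $\md_\delta\leq C$.
\end{itemize}
Averaging the weights given by (U) over well separated annuli, we see that for
$\Lambda\geq2$ and $\delta\leq r$ the curves that join $B(x,r)$ and
$X\setminus B(x,\Lambda r)$ have
\begin{equation}\label{E:Log}
\md_\delta\leq C(\log\Lambda)^{1-Q}.
\end{equation}

The \emph{combinatorial Loewner property} of~\cite{BK13} is stated for compact
spaces. It bounds $\md_\delta$ of the curves joining two disjoint continua
$E,F$ of diameter at least $\delta$, from above and below, by positive monotone
functions of $\dist(E,F)/\min\{\diam E,\diam F\}$. It implies linear
connectivity~\cite[Proposition~2.5]{BK13}, and also (L) and (U). Indeed, (U) is
trivial if $\delta$ is comparable to $r$. Otherwise, cover $B(x,r)$ and the
sphere of radius $2r$ by boundedly many continua of diameter a small fixed
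multiple of $r$, and apply the upper bound to each pair. For (L), apply the
lower bound to disjoint subcontinua of $E$ and $F$ of diameter at least
$r/(10D)$, and use~\eqref{E:Log} to discard the curves that leave $B(x,Lr)$.
The combinatorial Loewner property is a quasisymmetric invariant. It holds for
compact Ahlfors $Q$-regular $Q$-Loewner spaces and, with a suitable exponent,
for $S$, see~\cite[Theorems~2.6, 4.1]{BK13}.

\begin{lemma}\label{L:Basic}
Let $X$ be combinatorially Loewner.
\begin{itemize}
\item[(i)] For each ball $B$ there is $c>0$ such that the curves in $B$ of
diameter at least $c$ have $\Mod\geq c$.
\item[(ii)] There is $\Lambda_0\geq2$ with the following property. If
$\delta\leq r$ and each of two continua meets both $B(x,r)$ and
$X\setminus B(x,\Lambda_0r)$, then the curves that join them in
$B(x,\Lambda_0r)\setminus B(x,r)$ have $\md_\delta\geq1/C$.
\end{itemize}
\end{lemma}
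\no\emph{Proof.}
For (i), apply (L) to two small disjoint continua near the center of $B$. For
(ii), let $s=r\sqrt{\Lambda_0}$ and apply (L) to subcontinua that cross the
annulus $\{s\leq d(x,\cdot)\leq2s\}$ and lie in it. If $\Lambda_0$ is large, the
resulting curves stay in $B(x,\Lambda_0r)$, and by~\eqref{E:Log} those that meet
$B(x,r)$ have modulus at most $1/(2L)$.
\qed
\medskip

A point $y$ of a closed set $Y\subset X$ is a \emph{density point} of $Y$ if
$$
\sup\{\dist(z,Y): z\in B(y,r)\}=o(r)\quad\text{as}\ r\to0.
$$
A finite Borel measure $\mu$ has the \emph{density property} if, for every
closed set $Y$, $\mu$-almost every point of $Y$ is a density point. This
property passes to finite sums and to restrictions. A continuous function $u$ is
\emph{controlled} by $\mu$ if $\mu$ has the density property and
$$
\osc(u,B)^Q\leq\mu(B)
$$
for all balls $B$ of sufficiently small radius. We say that $X$ \emph{has
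controlled cutoffs} if for every ball $B(x,r)$ there is a function
$X\to[0,1]$ that equals 1 on $B(x,r)$, vanishes outside $B(x,2r)$, and is
controlled by a measure of total mass at most $C$.

An Ahlfors $Q$-regular space has controlled cutoffs. One takes a
$(1/r)$-Lipschitz cutoff and the restriction of $Cr^{-Q}\mathcal H^Q$ to
$B(x,3r)$, and applies the Lebesgue density theorem.

Let $\hat X$ be $X$ if $X$ is compact, and its one-point compactification
otherwise. Fix a compatible metric $\hat d$ on $\hat X$.

\begin{lemma}\label{L:Cutoffs}
Suppose that $X$ has controlled cutoffs, and let $\epsilon>0$.
\begin{itemize}
\item[(i)] There are finitely many controlled functions such that, whenever
$x,y\in X$ and $\hat d(x,y)\geq\epsilon$, one of them has oscillation 1 on
$\{x,y\}$.
\item[(ii)] For each neighborhood $O$ of a point $y\in\hat X$ there are a
smaller neighborhood $O'$ and a function $u$, controlled by a measure of mass
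less than $\epsilon$, such that $|u(z)-u(z')|=1$ for $z\in X\setminus O$ and
$z'\in X\cap O'$.
\end{itemize}
\end{lemma}
\no\emph{Proof.}
Part (i) follows from the compactness of $\hat X\times\hat X$. For (ii), average
the cutoffs of $N$ concentric balls with radii $4^kr$, $1\leq k\leq N$. Take
small balls centered at $y$ if $y\in X$, and large balls if $y=\infty$. On any
sufficiently small ball at most one of these cutoffs is non-constant. So the
average is controlled by $N^{-Q}$ times the sum of their measures, which has
mass at most $CN^{1-Q}$.
\qed

\section{Iterates of an embedding}\label{S:Iter}

\no
Let $X_0$ and $X$ be combinatorially Loewner with the same exponent $Q$, and let
$f\colon X_0\to X$ be a quasisymmetric embedding. Its image is complete, hence
closed. For $y\in f(X_0)$ we say that $f$ is $H$-\emph{round at} $(y,r)$ if
$$
d(a,a')\leq Hd(a,b)\quad\text{whenever}\quad
f(a),f(a')\in B(y,r),\ f(b)\notin B(y,2r).
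$$
It is $H$-\emph{round at} $y$ if this holds for all sufficiently small $r$.
Since $f^{-1}$ is quasisymmetric, there is $H_f$ such that $f$ is $H_f$-round at
every $(y,r)$.

The next proof is the usual covering argument for the quasi-invariance of
modulus, see~\cite{Ty98}, \cite[Theorem~2.6]{BK13}, and
\cite[Lemma~4.3]{Me10}. What matters to us is that the constant does not involve
$H_f$.

\begin{proposition}\label{P:Mod}
Let $u\colon X\to\R$ be controlled by $\mu$, and suppose that $f$ is $H$-round
at $\mu$-almost every point of $f(X_0)$. Let $A\subset X_0$ be compact, and let
$\Gamma$ be the family of curves $\gamma$ in $A$ with
$\osc(u\circ f,\gamma)\geq1$. Then
$$
\Mod(\Gamma)\leq M\mu(f(A)),
$$
where $M$ depends only on $H$ and the two spaces.
\end{proposition}
\no\emph{Proof.}
Let $r>0$ be so small that $\diam f(\gamma)>8r$ for all $\gamma\in\Gamma$ and
the control inequality holds for balls of radius $r$. Let $(y_i)$ be a maximal
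$r$-separated subset of $f(A)$, and put $B_i=B(y_i,r)$. Call $i$ \emph{good} if
$f$ is $H$-round at $(y_i',2r)$ for some $y_i'\in B_i\cap f(X_0)$, and in this
case put $H_i=H$. Otherwise call $i$ \emph{bad}, and put $y_i'=y_i$ and
$H_i=H_f$.

Let $P_i=f^{-1}(B(y_i',2r))$ and $P_i'=f^{-1}(B(y_i',4r))$. Then
$$
\dist(P_i,X_0\setminus P_i')\geq\frac{\diam P_i}{2H_i}.
$$
By (U) and the doubling property, for small $\delta$ the curves that join $P_i$
and $X_0\setminus P_i'$ have an admissible weight $\rho_i$ with
$\sum\rho_i^Q\leq C(H_i)$. We may take it to vanish outside the
$\delta$-neighborhood of $P_i'$, and so, for small $\delta$, outside
$f^{-1}(B(y_i,6r))$. These sets have bounded overlap.

The weight $\rho=\sum_i\osc(u,B_i)\rho_i$ is admissible for $\Gamma$. Indeed, if
$\gamma\in\Gamma$ and $f(\gamma)$ meets $B_i$, then $\gamma$ meets $P_i$ and
leaves $P_i'$. The sets $u(B_i)$ with such indices cover the interval
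$u(f(\gamma))$, whose length is at least one. Hence
$$
\Mod(\Gamma)\leq C\sum_iC(H_i)\mu(B_i)
\leq C'(H)\,\mu\Big(\bigcup_iB_i\Big)
+C'(H_f)\,\mu\Big(\bigcup_{i\ \rm bad}B_i\Big).
$$
Let $r\to0$ along a sequence. The first measure on the right tends to
$\mu(f(A))$. A point outside $f(A)$, or a point at which $f$ is $H$-round, lies
in no bad ball once $r$ is small. So the second measure tends to zero by
dominated convergence.
\qed

\begin{corollary}\label{C:Density}
If $X$ has controlled cutoffs, then $f(X_0)$ has a density point.
\end{corollary}
\no\emph{Proof.}
Take a closed ball $A$ in $X_0$ and the family of Lemma~\ref{L:Basic}(i) in it.
The images of its curves have $\hat d$-diameters bounded away from zero. By
Lemma~\ref{L:Cutoffs}(i) and Proposition~\ref{P:Mod} with $H=H_f$, some measure
with the density property gives positive mass to $f(A)$.
\qed
\medskip

We call $X$ \emph{infinitesimally rigid} if there is a single $H$ such that
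every quasisymmetric embedding of $X$ into itself is $H$-round at every density
point of its image.

\begin{theorem}\label{T:Iter}
Let $X$ be combinatorially Loewner and infinitesimally rigid, with controlled
cutoffs. Let $\alpha\colon\hat X\to\mathbb S^1$ be continuous, with non-zero
degree along some loop in $X$. If a quasisymmetric embedding $f\colon X\to X$
satisfies
$$
\deg(\alpha\circ f\circ\gamma)=\deg(\alpha\circ\gamma)
$$
for all loops $\gamma$ in $X$, then $f$ is onto.
\end{theorem}
\no\emph{Proof.}
Every iterate $f^j$ is a quasisymmetric embedding. By infinitesimal rigidity and
the density property, Proposition~\ref{P:Mod} holds with one constant $M$ for
all $f^j$ and all controlled functions.

Suppose that there is a closed ball $A\subset X\setminus f(X)$. The sets
$f^j(A)$ are pairwise disjoint, so $\mu(f^j(A))\to0$ for each finite measure
$\mu$. By Lemma~\ref{L:Cutoffs}(i), for each $\epsilon>0$ the modulus of the
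curves in $A$ whose image under $f^j$ has $\hat d$-diameter at least $\epsilon$
tends to zero. Lemma~\ref{L:Basic}(i) thus gives $c>0$ and curves $E_j\subset A$
of diameter at least $c$ such that the $\hat d$-diameter of $f^j(E_j)$ tends to
zero. We restrict $j$ to a subsequence along which $f^j(E_j)$ converges to a
point $y\in\hat X$. Call a sequence of curves $(F_j)$ \emph{collapsing} if
$f^j(F_j)\to y$.

We use the following observation. Suppose that $(F_j)$ is collapsing, that
$\Gamma_j$ is a family of curves that meet $F_j$ and lie in a fixed compact set,
and that $\inf_j\Mod(\Gamma_j)>0$. Then there is a collapsing sequence
$\gamma_j\in\Gamma_j$. To see this, take a neighborhood $O$ of $y$ and apply
Lemma~\ref{L:Cutoffs}(ii) with $M\epsilon<\inf_j\Mod(\Gamma_j)$. For large $j$
we have $f^j(F_j)\subset O'$, so the curves of $\Gamma_j$ whose image leaves $O$
have modulus at most $M\epsilon$. Some curve of $\Gamma_j$ is therefore mapped
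into $O$, and a diagonal argument finishes the proof of the observation.

Let $\gamma$ be a loop with $\deg(\alpha\circ\gamma)\neq0$, and let $0<r<c/2$.
Divide $\gamma$ by cyclically ordered points $x_1,\dots,x_n$ into arcs of
diameter at most $r$. By (L) and the observation, $E_j$ can be joined to a fixed
continuum in $B(x_i,r/2)$ by a collapsing sequence of curves. The union of such
a curve with $E_j$ is not contained in $\bar B(x_i,r)$. So for each $i$ there is
a collapsing sequence of curves $E_j^i\subset\bar B(x_i,r)$ of diameter at least
$r/2$. Applying (L) with $D=6$ and the observation again, we join $E_j^i$ to
$E_j^{i+1}$ by a collapsing sequence of curves in $B(x_i,3Lr)$. Here $L$ does
not depend on $r$.

These curves, connected by subcurves of the $E_j^i$, form a collapsing sequence
of loops $\gamma_j$. After reparametrization they are uniformly $Cr$-close to
$\gamma$. If $r$ is small enough, then
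$$
\deg(\alpha\circ f^j\circ\gamma_j)=\deg(\alpha\circ\gamma_j)
=\deg(\alpha\circ\gamma)\neq0.
$$
This is impossible for large $j$, because $f^j(\gamma_j)\to y$ and $\alpha$ is
continuous at $y$.
\qed

\section{Cutoff functions in the plane}\label{S:Plane}

\no
This section is devoted to the following theorem, which assumes neither symmetry
nor self-similarity.

\begin{theorem}\label{T:Plane}
A compact set $X\subset\C$ that is combinatorially Loewner in the Euclidean
metric has controlled cutoffs.
\end{theorem}

We use a discrete potential together with its conjugate function. This device
goes back to the rectangle tilings of~\cite{BSST}. Conjugate functions are used
in~\cite{Ra17} for metric surfaces and in~\cite{Kw20} for the standard carpet.
For planarity as a source of unique continuation on graphs, see~\cite{BCG}.

Write $D(x,r)$ for an open Euclidean disc, so that $B(x,r)=X\cap D(x,r)$. Tile
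the plane by closed squares of side $\delta$ centered at the points of
$\delta\Z^2$. For $A\subset X$, let $V(A)$ be the set of centers of the squares
that meet $A$. Let $\mG$ be the plane graph on $V(X)$ in which vertices at
distance $\delta$ are joined by a segment. If $A$ is connected, then $V(A)$
spans a connected subgraph. Conversely, by linear connectivity every path in
$\mG$ is within Hausdorff distance $C\delta$ of a curve in $X$. Put
$\Lambda=4\Lambda_0\geq8$.

\begin{lemma}\label{L:Graph}
Let $x\in X$ and $r\geq C_0\delta$, where $C_0$ is a large constant.
\begin{itemize}
\item[(i)] Let $E$ and $F$ be connected sets of vertices, each of which meets
both $D(x,r)$ and $\C\setminus D(x,\Lambda r)$. Let $w\geq0$ be a function on
the edges. Then $E$ and $F$ are joined by a path $P$ in the annulus
$A=\{r<|z-x|<\Lambda r\}$ with
$$
\sum_{e\in P}w(e)\leq C\Big(\sum_{e\subset A}w(e)^Q\Big)^{1/Q}.
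$$
\item[(ii)] There is $\psi\colon V(X)\to[0,1]$, equal to 1 in $D(x,r)$ and to 0
outside $D(x,2r)$, whose increments along edges satisfy
$\sum_e|d\psi(e)|^Q\leq C$.
\end{itemize}
\end{lemma}
\no\emph{Proof.}
For (i), replace paths in $E$ and $F$ that cross $A$ by nearby curves in $X$.
Apply Lemma~\ref{L:Basic}(ii), with radius $2r$, to these curves and to the
weight whose value at $z$ is the sum of $w$ over the edges within $C\delta$ of
$z$. This gives a curve whose length for this weight obeys the required bound.
Take for $P$ a simple path from $E$ to $F$ within $C\delta$ of that curve.

For (ii), by (U) and the doubling property there is an admissible weight $\rho$
with $\sum\rho^Q\leq C$ for the curves joining $B(x,4r/3)$ and
$X\setminus B(x,5r/3)$. Define the length of an edge to be the sum of $\rho$
over the points within $C\delta$ of it. Then every path from $D(x,r)$ to the
complement of $D(x,2r)$ has length at least one. Take $\psi=\max\{0,1-h\}$,
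where $h$ is the resulting distance to the vertices in $D(x,r)$.
\qed
\medskip

Fix non-degenerate continua $K_0,K_1\subset X$ with
$\dist(K_0,K_1)\geq3\diam K_1$. The constants $C$ below do not depend on them.
For small $\delta$, let $u_\delta\colon V(X)\to[0,1]$ minimize
$\sum_e|du_\delta(e)|^Q$ among the functions that equal 0 on $V(K_0)$ and 1 on
$V(K_1)$. We call these two vertex sets the \emph{plates}. Let $m_\delta$ be the
measure that puts the mass $|du_\delta(e)|^Q$ at the midpoint of each edge $e$.
Its total mass is at most $C$ by Lemma~\ref{L:Graph}(ii).

The \emph{current} along an oriented edge is
$i(e)=|du_\delta(e)|^{Q-2}du_\delta(e)$. By minimality it is divergence free off
the plates. Let $\Phi=\Phi_\delta>0$ be the total current from one plate to the
other. For $0\leq s\leq1$ the sets $\{u_\delta\geq s\}$ and
$\{u_\delta\leq s\}$ are connected. Indeed, a component containing no plate
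would have non-zero current of one sign on all its boundary edges.

Suppose that $r\geq C_0\delta$ and that $3\Lambda r$ is less than the diameters
of $K_0$ and $K_1$. For two vertices $z,z'\in D(x,r)$ with
$u_\delta(z)<u_\delta(z')$, apply Lemma~\ref{L:Graph}(i) to
$\{u_\delta\leq u_\delta(z)\}$ and $\{u_\delta\geq u_\delta(z')\}$, with
$w=|du_\delta|$. We obtain
$$
\osc(u_\delta,D(x,r))^Q\leq Cm_\delta(\{r<|z-x|<\Lambda r\}).
$$
Summing over disjoint annuli shows that the left side is $O(1/\log(1/r))$,
uniformly in $x$ and $\delta\leq r/C_0$. We can therefore restrict $\delta$ to a
sequence tending to zero along which $u_\delta$ converges uniformly to a
continuous function $u$ on $X$, and $m_\delta$ converges weakly to a measure $m$
on $X$. Then $\max_e|du_\delta(e)|\to0$, we have $u=0$ on $K_0$ and $u=1$ on
$K_1$, and for small $r$
\begin{equation}\label{E:Osc}
\osc(u,B(x,r))^Q\leq Cm(B(x,2\Lambda r)).
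\end{equation}

Contract a spanning tree of each plate. The faces of $\mG$ do not change, and
the divergence of the current becomes $0$ or $\pm\Phi$ at each vertex. Hence
there is a \emph{conjugate function} $v_\delta$ on the faces of $\mG$, with
values in the circle $\R/\Phi\Z$. Its jump across any edge that does not lie in
a plate is the current along that edge. For such an edge $e$, let $J(e)$ be the
closed arc of length $|i(e)|$ swept out by this jump. Let $I(e)$ be the closed
interval between the values of $u_\delta$ at the ends of $e$.

If $s\in(0,1)$ is not a value of $u_\delta$, the edges with $s\in I(e)$ form a
cut with both sides connected. Their dual edges thus form a simple cycle
$\ell_s$, which the current always crosses in the same direction. Consequently,
\begin{equation}\label{E:Tile}
\text{the arcs $J(e)$ with $s\in I(e)$ tile $\R/\Phi\Z$ in the cyclic order of
$\ell_s$.}
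\end{equation}

For $A\subset X$, let $\nu(A)$ be the upper limit, as $\delta\to0$, of the
diameter of the set of values of $v_\delta$ on the faces incident to $V(A)$. Put
$$
\omega(A)=\max\big\{\osc(u,A),\ \nu(A)^{1/(Q-1)}\big\}.
$$
If $A$ and $A'$ intersect, then
$\omega(A\cup A')\leq C\max\{\omega(A),\omega(A')\}$.

\begin{lemma}\label{L:Estimates}
If the ball on the right is disjoint from $K_0\cup K_1$, then
\begin{align}
m(B(x,r))&\leq C\osc(u,B(x,3r))^Q,\label{E:Cacc}\\
\nu(B(x,r))&\leq Cm(B(x,5r))^{1-1/Q}.\label{E:Conj}
\end{align}
\end{lemma}
\no\emph{Proof.}
Take $\psi$ from Lemma~\ref{L:Graph}(ii), and let $\bar\psi(e)$ be the larger of
its values at the ends of $e$. The function $\psi^Q(u_\delta-u(x))$ vanishes on
the plates, so its differential is orthogonal to the current. This gives
$$
\sum_e\bar\psi^Q|du_\delta|^Q\leq
Q\sup_{D(x,2r+\delta)}|u_\delta-u(x)|\sum_e(\bar\psi|du_\delta|)^{Q-1}|d\psi|.
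$$
H\"older's inequality and a passage to the limit prove~\eqref{E:Cacc}.

For~\eqref{E:Conj}, take $\psi$ for the radius $2r$. Two faces incident to
$V(B(x,r))$ are joined by a segment in $D(x,3r/2)$ that avoids the vertices. The
difference of the values of $v_\delta$ on them is the signed current across this
segment. Since $u_\delta$ increases along the current, the current is a positive
combination of simple paths that follow its direction from one plate to the
other. Such a path meets $D(x,4r)$ in crosscuts. A crosscut divides the disc
into two parts, so its intersection number with the segment is $0$ or $\pm1$. If
it meets the segment, then the sum of $|d\psi|$ over its edges is at least one.
The current across the segment is therefore at most
$$
\sum_e|i(e)||d\psi(e)|\leq Cm_\delta(D(x,4r+\delta))^{1-1/Q}
$$
in absolute value, and we let $\delta\to0$.
\qed
\medskip

The next lemma is the main step. It says that if the potential and its conjugate
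are both almost constant on a continuum, then the potential is almost constant
on a neighborhood of definite size.

\begin{lemma}\label{L:Main}
There is $\kappa>0$, depending only on $X$, with the following property. Let
$K\subset X$ be a continuum with $0<\diam K\leq\min\{\diam K_0,\diam K_1\}$. Let
$x\in K$ and $r=\kappa\diam K$, and suppose that
$\osc(u,B(x,r))<\min\{u(x),1-u(x)\}$. Then
$$
\osc(u,B(x,r))\leq C\omega(K).
$$
\end{lemma}
\no\emph{Proof.}
Put $a=u(x)$, $2t=\sup_{B(x,r)}|u-a|$, and $\tau=t^{Q-1}$. We may assume that
$t>0$. It is enough to derive a contradiction from the inequalities
$\osc(u,K)<t/8$ and $\nu(K)<\tau/2$. Assuming them, fix $\delta$ so small that
$r\geq C_0\delta$ and the following hold:
\begin{itemize}
\item $|du_\delta|<t/8$ on every edge, and $|u_\delta-a|<t/8$ on $V(K)$;
\item on the faces incident to $V(K)$, the function $v_\delta$ is within
$\tau/2$ of some $b\in\R/\Phi\Z$;
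\item $|u_\delta-a|>t$ at some vertex in $D(x,2r)$.
\end{itemize}
The interval $I_0=[a-t,a+t]$ lies in $(0,1)$. So each of the connected sets
$$
E^-=\{u_\delta\leq a-t\},\qquad E^+=\{u_\delta\geq a+t\}
$$
contains a plate. One of them meets $D(x,2r)$.

Let $J_0$ be the closed $\tau$-neighborhood of $b$. Let $R$ be the set of edges
$e$ such that $I(e)$ meets $I_0$ and $J(e)$ meets $J_0$. Since
$|i(e)|\leq\tau$, it follows from~\eqref{E:Tile} that
$$
\sum_{e\in R}|du_\delta(e)|^Q
=\int\sum_{e\in R,\ s\in I(e)}|i(e)|\,ds\leq4t\cdot4\tau=16t^Q.
$$
Let $N\geq18$ be a large constant. If $\kappa$ is small, there are $N$ disjoint
annuli centered at $x$, each with ratio of radii $\Lambda$, between the radii
$2r$ and $(\diam K)/3$. Choose nine of them, $A_1,\dots,A_9$ in increasing
order, such that
\begin{equation}\label{E:Small}
\sum_{e\in R,\ e\subset A_k}|du_\delta(e)|^Q\leq32t^Q/N.
\end{equation}

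\smallskip\no\emph{Step 1: a closed curve that avoids $E^\pm$.}
The set $V(K)$ and one of the sets $E^\pm$ cross all these annuli. Apply
Lemma~\ref{L:Graph}(i), with $w=|du_\delta|$ on $R$ and $w=0$ elsewhere, in each
of the five annuli with odd index. If $N$ is large, we obtain in each a path
from $V(K)$ to $E^+\cup E^-$ along which the sum of $w$ is at most $t/10$. Stop
it at the first vertex where $|u_\delta-a|\geq t/2$. For three of the stopped
paths, say $P_1,P_2,P_3$, the final sign of $u_\delta-a$ is the same. The two
signs are treated alike, and we assume that it is positive.

Each $P_k$ crosses every level in $(a+t/8,a+t/2)$. The levels crossed by the
edges of $P_1\cup P_2\cup P_3$ that belong to $R$ have measure at most
$3t/10<3t/8$. So there is a level $s$ in this interval, not a value of
$u_\delta$, that each $P_k$ crosses along an edge $e_k\notin R$. Thus $J(e_k)$
misses $J_0$. By~\eqref{E:Tile}, the edges of $\ell_s$ whose arcs miss $J_0$ are
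consecutive. They form a dual path $\Pi$ that crosses $e_1,e_2,e_3$, and
$v_\delta\notin J_0$ on every face that $\Pi$ visits.

Fix a vertex of $V(K)$ and a point of $\Pi$. Join them by a curve $T_k$ that
runs in the subgraph spanned by $V(K)$ to the initial vertex $p_k$ of $P_k$,
follows $P_k$ to the midpoint of $e_k$, and then follows $\Pi$. These curves
avoid the connected subgraphs spanned by $E^+$ and $E^-$. Two of them, say $T_1$
and $T_2$, cross a fixed generic arc from $E^-$ to $E^+$ with the same parity.
Together they form a closed curve $Z$ whose winding number modulo 2 is constant
on $E^+\cup E^-$.

\smallskip\no\emph{Step 2: a curve that crosses $Z$ an odd number of times.}
Let $A$ be an annulus with even index between those that contain $P_1$ and
$P_2$. Lemma~\ref{L:Graph}(ii) gives a function $\psi$ that equals 1 on the
inner side of $A$ and 0 on the outer side, with $d\psi$ supported on edges in
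$A$. By~\eqref{E:Small} and H\"older's inequality, for large $N$ we have
$$
\sum_{e\in R}|i(e)||d\psi(e)|\leq C(32t^Q/N)^{1-1/Q}\leq\tau/4.
$$
By the coarea formula, for some $\lambda\in(0,1)$ the set $\Sigma$ of edges that
leave $\{\psi>\lambda\}$ satisfies
\begin{equation}\label{E:Cut}
\sum_{e\in\Sigma\cap R}|i(e)|\leq\tau/4.
\end{equation}
The cut $\Sigma$ separates $p_1$ from $p_2$. So the part $Z_0$ of $Z$ that joins
them in $V(K)$ traverses edges of $\Sigma$ an odd number of times.

The edges dual to a cut split into edge-disjoint cycles. Delete from these
cycles the duals of all edges with an end in $E^+\cup E^-$. None of these edges
belongs to $Z_0$. What remains is a collection of dual paths and cycles, and one
of them, $\beta$, crosses $Z_0$ an odd number of times.

Every edge $e$ crossed by $\beta$ has $I(e)\subset I_0$. Moreover, $\beta$
visits a face incident to $V(K)$, where $v_\delta$ is within $\tau/2$ of $b$.
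Move along $\beta$ from this face in either direction. As long as
$v_\delta\in J_0$, the next edge crossed belongs to $R$. By~\eqref{E:Cut} and
induction, $v_\delta$ stays within $3\tau/4$ of $b$ on all of $\beta$. Therefore
$\beta$ and $\Pi$ have no face in common. Also, $\beta$ crosses no edge of $P_1$
or $P_2$, as these lie in other annuli. Hence $\beta$ crosses $Z$ an odd number
of times.

It follows that $\beta$ is not closed. So each of its two end faces is incident
to a vertex of $E^+\cup E^-$. Extend $\beta$ to these vertices within the end
faces. This adds no crossing with $Z$, since $\Pi$ does not enter those faces.
We have joined two points of $E^+\cup E^-$ by a curve that crosses $Z$ an odd
number of times, which contradicts Step~1.
\qed

\begin{lemma}\label{L:Doubling}
Let $O=\{1/5<u<4/5\}$. There is $r_0>0$ such that for $x\in O$ and $r<r_0$
$$
\osc(u,B(x,6r))^Q\leq Cm(B(x,r)),\qquad m(B(x,2r))\leq Cm(B(x,r)).
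$$
\end{lemma}
\no\emph{Proof.}
All sets in this proof lie in $B(x,Cr)$. Since $u$ is uniformly continuous, we
can choose $r_0$ so that the preceding estimates apply to them. If $K$ is a
continuum and $y\in K$, then Lemma~\ref{L:Main}, \eqref{E:Cacc},
and~\eqref{E:Conj} give in turn
\begin{equation}\label{E:Spread}
\omega\big(B(y,\kappa(\diam K)/15)\big)\leq C\omega(K).
\end{equation}
Let $s=r/(2\Lambda)$, and start with a continuum $K\subset B(x,s)$ that contains
$x$ and has diameter at least $s/2$. By~\eqref{E:Osc} and~\eqref{E:Conj},
$\omega(K)^Q\leq Cm(B(x,r))$. As $X$ is doubling and linearly connected, any
$z\in B(x,6r)$ can be reached from $x$ by a chain of at most $C$ curves, each of
diameter less than $\kappa s/30$. Adjoin these curves to $K$ one at a time.
By~\eqref{E:Spread}, each of them increases $\omega$ by at most a constant
factor. Hence $|u(z)-u(x)|^Q\leq Cm(B(x,r))$. This proves the first inequality,
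and the second follows from it and~\eqref{E:Cacc}.
\qed
\medskip

\no\emph{Proof of Theorem~\ref{T:Plane}.}
The restriction $m|_O$ has the density property. Indeed, let $Y$ be closed. By
the Besicovitch differentiation theorem, $m$-almost every $y\in Y\cap O$ lies in
the support of $m$ and satisfies $m(B(y,r)\setminus Y)=o(m(B(y,r)))$. By
Lemma~\ref{L:Doubling}, a ball of radius $\epsilon r$ in $B(y,r)$ carries at
least a fraction $c(\epsilon)>0$ of $m(B(y,r))$. So it meets $Y$ when $r$ is
small.

Let $w=\min\{1,\max\{0,3u-1\}\}$. A sufficiently small ball on which $w$ is not
constant lies in $O$. By Lemma~\ref{L:Doubling}, $w$ is controlled by $Cm|_O$, a
measure of mass at most $C$. It equals 0 on $K_0$ and 1 on $K_1$.

Now consider a ball $B(x,r)$. If $B(x,2r)=X$, the constant 1 is a cutoff.
Otherwise, cover $B(x,r)$ by non-degenerate continua $K_1^j$, and the shell
$\{z\in X: 3r/2\leq|z-x|\leq2r\}$ by non-degenerate continua $K_0^k$. We can do
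this with at most $C$ continua, each of diameter at most $r/20$ and meeting the
set that it helps to cover. Let $w_{jk}$ be the function constructed for the
pair $K_0^k,K_1^j$. Then $\max_j\min_kw_{jk}$ equals 1 on $B(x,r)$ and vanishes
on the shell. Redefine it to be zero outside $B(x,2r)$. The result is controlled
by the sum of the measures that control the $w_{jk}$.
\qed

\section{Co-Hopfian groups}\label{S:Groups}

\no
The \emph{cross-ratio} of four points is
$$
[x_1,x_2,x_3,x_4]=\frac{d(x_1,x_2)\,d(x_3,x_4)}{d(x_1,x_3)\,d(x_2,x_4)}.
$$
Let $\theta$ be a homeomorphism of $[0,\infty)$. An embedding is
$\theta$-\emph{quasi-M\"obius} if it takes each quadruple of cross-ratio $t$ to
one of cross-ratio at most $\theta(t)$. For compact spaces, an embedding is
quasi-M\"obius if and only if it is quasisymmetric.

We give the boundary of a hyperbolic group any metric quasisymmetric to a visual
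one, and use the following standard facts, see~\cite{BK02}. The group acts by
uniformly quasi-M\"obius homeomorphisms. There is $\epsilon_0>0$ such that each
triple of distinct points is taken by some group element to an
$\epsilon_0$-separated triple. A sequence of uniformly quasi-M\"obius embeddings
between compact spaces, each taking some $\epsilon_0$-separated triple to an
$\epsilon_0$-separated triple, subconverges uniformly to a quasi-M\"obius
embedding. The next lemma is a version of the zooming argument used
in~\cite{BK02}.

\begin{lemma}\label{L:Zoom}
Let $f\colon\dee_\infty G_0\to\dee_\infty G$ be a quasisymmetric embedding, and
let $y=f(x)$ be a density point of its image $Y$. Let $c\neq x$, and let
$a_k\neq b_k$ tend to $x$ with $d(f(a_k),y)\leq d(f(a_k),f(b_k))$. Suppose that
$g_k\in G_0$ and $h_k\in G$ take $(a_k,b_k,c)$ and $(f(a_k),f(b_k),f(c))$,
respectively, to $\epsilon_0$-separated triples. Then $h_k\circ f\circ g_k^{-1}$
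subconverges uniformly to a quasisymmetric homeomorphism onto $\dee_\infty G$.
\end{lemma}
\no\emph{Proof.}
Pass to a subsequence along which the maps converge to an embedding $F$ and the
separated triples converge as well. The three limit points in $\dee_\infty G$
lie in the image of $F$. Let $z$ be any other point, and put $z_k=h_k^{-1}(z)$
and $r_k=d(f(a_k),f(b_k))$. The cross-ratio $[f(a_k),z_k,f(b_k),f(c)]$ stays
away from $0$ and $\infty$, so $d(z_k,f(a_k))$ is comparable to $r_k$. Since $y$
is a density point, there are $y_k\in Y$ with $d(z_k,y_k)=o(r_k)$. Then
$[z_k,y_k,f(a_k),f(c)]\to0$. Applying $h_k$, we get $h_k(y_k)\to z$. Hence $z$
lies in the image of $F$.
\qed

\begin{theorem}\label{T:Groups}
Let $X$ be the boundary of a hyperbolic group. Suppose that
\begin{itemize}
\item[(a)] $X$ is combinatorially Loewner and has controlled cutoffs, both with
exponent $Q$;
\item[(b)] there is $\theta$ such that all quasisymmetric homeomorphisms of $X$
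are $\theta$-quasi-M\"obius;
\item[(c)] some continuous map $\alpha\colon X\to\mathbb S^1$ has non-zero
degree along a loop.
\end{itemize}
Then $X$ is quasisymmetrically co-Hopfian. More generally, if the boundary $X_0$
of a hyperbolic group is combinatorially Loewner with exponent $Q$, then every
quasisymmetric embedding of $X_0$ into $X$ is onto.
\end{theorem}
\no\emph{Proof.}
We first show that $X$ is infinitesimally rigid with
$H=\theta(\theta(\theta(3))+1)+2$. Let $f\colon X\to X$ be a quasisymmetric
embedding and let $y=f(x)$ be a density point of $f(X)$. Suppose that $r_k\to0$
and that $a_k,a_k',b_k$ violate $H$-roundness at $(y,r_k)$. Then
$$
Hd(a_k,b_k)<d(a_k,a_k')\leq H_fd(a_k,b_k).
$$
So the three points tend to $x$ and their mutual distances are comparable. Fix
$c\neq x$, and let $F$ be the homeomorphism given by Lemma~\ref{L:Zoom}. The
cross-ratios of $a_k,a_k',b_k,c$ in any order are bounded. We may thus assume
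that the images of these points under $g_k$ converge to four distinct points.

For large $k$ we have $[f(a_k),f(a_k'),f(b_k),f(c)]\leq3$. Apply $h_k$, pass to
the limit, and apply $F^{-1}$. By (b), the four limit points have cross-ratio at
most $\theta(\theta(3))$. Applying $g_k^{-1}$, we get
$[a_k,a_k',b_k,c]\leq H-2$ for large $k$. But this cross-ratio is asymptotic to
$d(a_k,a_k')/d(a_k,b_k)>H$, a contradiction.

Now let $f\colon X\to X$ be any quasisymmetric embedding. By
Corollary~\ref{C:Density} its image has a density point $f(x)$.
Lemma~\ref{L:Zoom}, with $a_k=x$, gives quasisymmetric homeomorphisms
$F,g_k,h_k$ of $X$ such that
$$
f_k=F^{-1}\circ h_k\circ f\circ g_k^{-1}
$$
converges uniformly to the identity. For large $k$ the map $\alpha\circ f_k$ is
homotopic to $\alpha$. By Theorem~\ref{T:Iter}, $f_k$ is onto, and hence so
is~$f$.

Finally, for $f\colon X_0\to X$, Corollary~\ref{C:Density} and
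Lemma~\ref{L:Zoom} give a quasisymmetric homeomorphism $F\colon X_0\to X$. Then
$f\circ F^{-1}$ is onto by what we have just proved.
\qed
\medskip

A \emph{Schottky set} is the complement in the 2-sphere of a union of at least
three pairwise disjoint open round discs. By~\cite[Theorem~1.1]{BKM09}, a
quasisymmetric map of a Schottky set of area zero onto a Schottky set is the
restriction of a M\"obius transformation, possibly orientation reversing.

\medskip
\no\emph{Proof of Theorem~\ref{T:Carpet}.}
The boundary of $G$ is quasisymmetric to its limit set $X$, which is a Schottky
set of area zero. We may assume that $X\subset\C$. Condition (a) of
Theorem~\ref{T:Groups} holds by Theorem~\ref{T:Plane}, and (b) holds with
$\theta(t)=t$ by the result just quoted. For (c), take $\alpha(z)=(z-a)/|z-a|$,
where $a$ lies in a bounded complementary disc.
\qed
\medskip

\no\emph{Proof of Theorem~\ref{T:Building}.}
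By the work of Bourdon and Pajot~\cite{BP99,BP00}, see also~\cite{Xi06}, the
boundary $X$ of $\Delta$ carries an Ahlfors $Q$-regular $Q$-Loewner metric, with
$Q>1$, that is quasisymmetric to a visual one. This gives (a). Every
quasi-isometry of $\Delta$ is at a bounded distance from an
automorphism~\cite{BP00,Xi06}. Quasisymmetric homeomorphisms of $X$ are induced
by quasi-isometries, hence by automorphisms, and this gives (b). Since $X$ has
topological dimension one, a homeomorphism from the boundary circle of an
apartment to $\mathbb S^1$ extends continuously to $X$. This gives (c).
\qed

\section{The double of the standard carpet}\label{S:Double}

\no
There is no group to zoom with on $DS$, so we apply Theorem~\ref{T:Iter} to
unbounded tangents of $S$. The stabilization and continuation arguments below
have counterparts for maps with open image in~\cite{Me14}, \cite{BM20},
and~\cite{WW26}. Those rest on the theory of Schottky maps, which does not apply
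to general embeddings.

A \emph{cell of level} $n$ is one of the $8^n$ copies of $S$ of side $3^{-n}$
that make up $S$. The cells of $DS$ are those of its two halves. A
\emph{rescaling} is a map $z\mapsto3^nz-c$ with $n\geq0$ and $c\in\Z^2$. If
$n\to\infty$ and the rescaled copies of $S$ meet a fixed bounded set, then along
a subsequence they stabilize on every bounded set. We call the limit $W$ a
\emph{tangent}. Limits of rescaled tangents are again tangents.

A tangent is unbounded and has arbitrarily large square holes. Its
compactification $\hat W$ is a Sierpi\'nski carpet of area zero in the sphere.
Conditions (L) and (U), linear connectivity, and the existence of controlled
cutoffs are scale invariant, and each involves only one bounded set at a time.
They hold for $S$, the last one by Theorem~\ref{T:Plane}. So they hold for every
tangent.

Let $f$ be a quasisymmetric embedding of $S$, or of a tangent, into itself.
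Rescale the source about a point $x$, and the target about $f(x)$ by matching
powers of 3. By the Arzel\`a--Ascoli theorem the resulting maps subconverge to a
quasisymmetric embedding of one tangent into another. We call it a
\emph{blow-up} of $f$ at $x$. It is onto if $f(x)$ is a density point of the
image.

\begin{lemma}\label{L:Tangents}
There are uniformly quasisymmetric homeomorphisms $\beta_W$ of $\C$, one for
each tangent $W$, with the following property. If $g\colon W\to W'$ is a
quasisymmetric homeomorphism, then $\beta_{W'}\circ g\circ\beta_W^{-1}$ is the
restriction of a similarity. In particular, all such maps $g$ are uniformly
quasisymmetric, and each tangent is infinitesimally rigid.
\end{lemma}
\no\emph{Proof.}
The peripheral circles of $S$ are uniformly relatively separated uniform
quasicircles. By~\cite[Theorem~1.1]{Bo11}, some quasiconformal homeomorphism
$\beta$ of the sphere takes them all to round circles. We may assume that it
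fixes $\infty$. Precompose $\beta$ with the inverses of the rescalings that
define $W$, normalize by similarities so that $0$ and $1$ are fixed, and let
$\beta_W$ be a subsequential limit. The complementary components of $\beta_W(W)$
are limits of round discs, so $\beta_W(\hat W)$ is a Schottky set. It has area
zero because $\beta_W$ is quasiconformal. By~\cite[Theorem~1.1]{BKM09}, the map
$\beta_{W'}\circ g\circ\beta_W^{-1}$ is M\"obius, and it fixes $\infty$.

Suppose that an embedding $f\colon W\to W$ fails to be $H$-round at $(y,r_k)$,
where $y$ is a density point of $f(W)$, $r_k\to0$, and $H\geq2$. For the
offending triples, $|a_k-a_k'|$ is comparable to $|a_k-b_k|$, and
$|f(a_k)-f(b_k)|$ is comparable to $r_k$. Blowing up at these scales gives a
quasisymmetric homeomorphism $g$ between tangents and points $a\neq b$ and $a'$
with
$$
|g(a)-g(a')|\leq2|g(a)-g(b)|,\qquad|a-a'|\geq H|a-b|.
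$$
The uniform quasisymmetry of $g^{-1}$ bounds $H$ independently of $f$.
\qed

\begin{lemma}\label{L:Liouville}
Let $g$ be a quasisymmetric embedding of a tangent $W$ into itself. Suppose that
either $|g(z)-z|$ is bounded, or $g$ is the identity on a non-empty open subset
of $W$. Then $g$ is the identity.
\end{lemma}
\no\emph{Proof.}
Let $a$ and $b$ be the centers of two square holes of $W$. In the first case we
take the holes much larger than $\sup|g(z)-z|$. In the second we take holes
whose boundaries are fixed pointwise.

The map $g$ preserves the winding numbers of loops about $a$ and $b$. In the
first case the linear homotopy shows this. In the second, extend $g$ by
$g(\infty)=\infty$. An embedding of a carpet takes its peripheral circles to
those of the image, and so extends hole by hole to a homeomorphism of the
sphere~\cite{Wh58}. We can take this extension to be the identity on the two
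chosen holes. It then preserves the orientation and fixes $a,b$, and $\infty$.

Theorem~\ref{T:Iter}, with $\alpha(z)=\exp(i\arg\frac{z-a}{z-b})$, now shows
that $g$ is onto. So $T=\beta_W\circ g\circ\beta_W^{-1}$ is a similarity. In the
second case $T$ fixes a circle pointwise, and thus is the identity. In the first
case $g$ permutes the peripheral circles, and large ones are far from each
other. So $g$ maps the boundary of each chosen hole to itself, with degree one.
Then $T$ preserves the orientation and fixes the centers of two disjoint discs,
and again it is the identity.
\qed

\begin{lemma}\label{L:Local}
Let $U$ be an open subset of $S$.
\begin{itemize}
\item[(i)] If uniformly quasisymmetric embeddings $g_k\colon U\to S$ converge
uniformly to the identity, then on each compact subset of $U$ they are
eventually equal to the identity.
\item[(ii)] If $g\colon U\to S$ is a quasisymmetric embedding, then the interior
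$V$ of its fixed point set is closed in $U$.
\end{itemize}
\end{lemma}
\no\emph{Proof.}
For (i), put $d_k(z)=|g_k(z)-z|$ and choose $N_k\to\infty$ with
$N_k\sup d_k\to0$. Suppose that, for infinitely many $k$, we have $d_k(z)>0$ at
some point $z$ of a fixed compact set. If $B(z,N_kd_k(z))$ contains a point
where $d_k>2d_k(z)$, move to that point, and repeat. The process stops at a
point $z_k$ after a total displacement of at most $2N_k\sup d_k$. So for large
$k$ the ball $B(z_k,N_kd_k(z_k))$ lies in $U$, and $d_k\leq2d_k(z_k)$ on it.
Apply to the source and the target the same rescaling about $z_k$, with
$1\leq3^nd_k(z_k)<3$. A subsequential limit is a quasisymmetric embedding of a
tangent into itself. It moves every point by at most 6, and some point by at
least 1. This contradicts Lemma~\ref{L:Liouville}. Note that (i) holds for
tangents too, since their bounded parts are rescaled parts of $S$.

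For (ii) we use the path metric of $S$, which is bi-Lipschitz to the Euclidean
one. If $V$ is not closed in $U$, there is $x\in V$ such that a point $z$ of
$S\setminus V$ nearest to $x$ lies in $U$. Consider the point at distance $s$
from $z$ on a geodesic from $z$ to $x$. The ball of radius $s$ about it lies in
$V$. Hence the maps obtained from $g$ by applying the same rescalings about $z$
to the source and the target fix balls of definite size at bounded distance from
the origin. They subconverge to a quasisymmetric embedding of a tangent into
itself that is the identity on an open set. By Lemma~\ref{L:Liouville} this
limit is the identity. By (i), $g$ is the identity near $z$, which contradicts
$z\notin V$.
\qed

\begin{lemma}\label{L:Finite}
There is $N$ with the following property. Let $f_0,\dots,f_N$ be quasisymmetric
embeddings of $S$ into itself. Suppose that there is $x\in S$ such that each
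$f_j(x)$ is a density point of $f_j(S)$. Then there are $j<k$ and a cell
contained in $f_j(S)$ that $f_k\circ f_j^{-1}$ maps onto a cell by a similarity.
\end{lemma}
\no\emph{Proof.}
Blow up all the maps at $x$, using the same rescalings of the source. We obtain
homeomorphisms $g_j\colon W\to W_j$. We can choose the rescalings so that
$S\subset W$, $|g_j(0)|\leq1$, and $1\leq\diam g_j(S)\leq3$. By
Lemma~\ref{L:Tangents}, the restrictions $g_j|_S$ belong to a fixed compact
family of maps. Also, there are only finitely many possibilities for
$W_j\cap D(0,10)$.

Fix a cell $\sigma$ and an open set $U\supset\sigma$ of $S$ whose closure misses
the outer square. Given $\epsilon>0$, if $N$ is large enough there are $j<k$
such that $W_j$ and $W_k$ agree in $D(0,10)$ and $|g_j-g_k|<\epsilon$ on $S$.
For small $\epsilon$, the map $g_j^{-1}\circ g_k$ takes $U$ into $S$, is close
to the identity, and has a universal distortion function. By
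Lemma~\ref{L:Local}(i), there is a universal $\epsilon$ for which this forces
$g_j=g_k$ on $\sigma$.

The rescaled copies of $f_j$, followed by $g_j^{-1}$, converge to the identity
on $U$. By Lemma~\ref{L:Local}(i) again, these copies eventually coincide with
$g_j$ on $\sigma$, and the same is true for $f_k$ and $g_k$. The set
$g_j(\sigma)$ has non-empty interior in $W_j$. Undoing the rescalings, we find a
non-empty open subset of $S$ on which $f_k\circ f_j^{-1}$ has the form
$z\mapsto3^nz+c$, with $n\in\Z$ and $c\in\Z[1/3]^2$. Any sufficiently small cell
in this set has the required property.
\qed
\medskip

\no\emph{Proof of Theorem~\ref{T:Double}.}
Let $f\colon DS\to DS$ be a quasisymmetric embedding, and let $N$ be as in
Lemma~\ref{L:Finite}. Call the common outer square of the two halves the
\emph{seam}. Its preimage under each $f^j$ is closed and nowhere dense, because
no cell embeds in a circle. So there is a cell $\sigma_0$ such that
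$f^j(\sigma_0)$ misses the seam for $0\leq j\leq N$. Each of these sets lies in
one half, and we can regard $f^j|_{\sigma_0}$ as a quasisymmetric embedding of
$S$ into~$S$.

By Corollary~\ref{C:Density}, there is $x\in\sigma_0$ such that $f^N(x)$ is a
density point of $f^N(\sigma_0)$. Then $f^j(x)$ is a density point of
$f^j(\sigma_0)$ for each $j\leq N$. Otherwise there would be $\epsilon>0$ and
points $z_n\neq f^j(x)$ tending to $f^j(x)$ with
$\dist(z_n,f^j(\sigma_0))\geq\epsilon\,d(z_n,f^j(x))$, and the quasisymmetric
map $f^{N-j}$ would take them to a sequence of the same kind for
$f^N(\sigma_0)$. By Lemma~\ref{L:Finite}, a positive iterate $h$ of $f$ maps a
cell of some level $n$ onto a cell of some level $l$ by a similarity. We may
assume that $n,l\geq1$.

We claim that all cells of level $n$ are mapped in this way. Suppose that
$\sigma$ is, and let $\sigma'$ be a cell of level $n$ that shares a side $e$
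with it. There is a second cell $\sigma''$ of level $l$ along the side $h(e)$ of
$h(\sigma)$. For if there were none, $h(\sigma)$ would be a neighborhood of the
midpoint of $h(e)$, and $h$ would not be injective on $\sigma\cup\sigma'$.

Let $U$ be the union of $\sigma$ and $\sigma'$ with their outer squares removed
and the open side $e$ put back. Define $U'$ in the same way from $h(\sigma)$,
$\sigma''$, and $h(e)$. These are connected open subsets of $DS$. By unfolding
and scaling we identify both with the same open subset of $S$, in such a way
that $h$ becomes the identity on $U\cap\sigma$. By Lemma~\ref{L:Local}(ii),
applied locally, the interior of the set where $h$ is the identity is closed in
$U$. So it is all of $U$, and $h$ maps $\sigma'$ onto $\sigma''$ by a
similarity. Any two cells of level $n$ are connected by a chain of cells with
common sides, and the claim follows.

Two distinct cells of the same positive level have two sides in common exactly
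when they are the two cells at one of the four corners of the seam. Hence $h$
takes corners to corners. Adjacent corners are joined by $3^n$ sides of cells of
level $n$, so their images are joined by a path of length $3^{n-l}$. Distinct
corners are at distance at least 1, and thus $l\leq n$. On the other hand, $h$
maps the $2\cdot8^n$ cells of level $n$ injectively to the $2\cdot8^l$ cells of
level $l$. Therefore $l=n$ and $h$ is onto. It follows that $f$ is onto.
By~\cite[Theorem~1.2]{BM20}, every quasisymmetric homeomorphism of $DS$ is an
isometry.
\qed

\end{document}
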